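\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\e}{\varepsilon}
\newcommand{\dG}{d\Gamma}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{On the mass gap of the lattice Schwinger model\\ in the continuum limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
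The Kogut--Susskind Hamiltonian of quantum electrodynamics in one space dimension is shown
to have a spectral gap, uniformly in the volume and the lattice spacing, when the spacing and
the fermion mass are small. For massless fermions, the infinite volume limit of the gap tends
to Schwinger's value $g/\sqrt{\pi}$ as the spacing tends to zero.
\end{abstract}

\section{Introduction}

We consider the Schwinger model on a periodic lattice, in the Hamiltonian formulation of
\cite{KS,BSK}. Let $h>0$ be the lattice spacing, let $N\geq4$ be even, and put $L=Nh$.
Each site $x\in\Z/N\Z$ carries a fermion annihilation operator $\chi_x$, and we write
$n_x=\chi_x^*\chi_x$. Each link $(x,x+1)$ carries a copy of $\ell^2(\Z)$, on which
$E_x|e\rangle=e|e\rangle$ and $U_x|e\rangle=|e+1\rangle$. The physical Hilbert space $\cH_h$
is the subspace on which the Gauss law
\begin{equation}\label{eq-gauss}
E_x-E_{x-1}=n_x-\tfrac12\bigl(1-(-1)^x\bigr),\qquad x\in\Z/N\Z,
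\end{equation}
holds. For a charge $g>0$, a mass $m\in\R$ and an angle $\theta\in\R$, the Hamiltonian on $\cH_h$ is
\[
H_h=\frac{g^2h}{2}\sum_x\Bigl(E_x+\frac{\theta}{2\pi}\Bigr)^2
-\frac1{2h}\sum_x\bigl(\chi_x^*U_x\chi_{x+1}+\chi_{x+1}^*U_x^*\chi_x\bigr)
+m\sum_x(-1)^xn_x .
\]
The factor $i$ that is often put in the hopping term can be absorbed into $U_x$ by a unitary
transformation. The operator $H_h$ has compact resolvent, and its spectrum is $2\pi$-periodic in
$\theta$. We list the eigenvalues with multiplicity as $\cE_0\leq\cE_1\leq\cdots$, and we study the gap
\[
\Delta_N=\Delta_N(h,m,\theta)=\cE_1-\cE_0 .
\]

Schwinger \cite{S} found that the massless continuum theory describes a free boson of mass
$g/\sqrt\pi$. Whether the lattice model reproduces this mass, when first $N\to\infty$ and then
$h\to0$, is a question going back to Banks, Susskind and Kogut \cite{BSK}. In lattice units this is
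a weak coupling problem for gapless fermions with a linearly growing interaction, so that even
the positivity of the gap at fixed small $h$ requires a proof. Our main result answers the question.

\begin{thm}\label{thm-main}
There are absolute constants $\e_0,L_1,C>0$ such that the following statements hold in the range
$gh\leq\e_0$, $|m|\leq\e_0g$, $\theta\in\R$.
\begin{enumerate}
\renewcommand{\labelenumi}{{\rm(\arabic{enumi})}}
\item The limit $\Delta_\infty(h,m,\theta)=\lim_{N\to\infty}\Delta_N$ exists. For all even $N$ with $gL\geq L_1$,
\[
\frac g2\leq\Delta_N\leq g,\qquad |\Delta_N-\Delta_\infty|\leq C\,\frac{\log(gL)}{L}.
\]
\item For fixed $g$, $\Delta_\infty(h,m,\theta)$ has a limit $M(m_*,\theta_*)$ as
$(h,m,\theta)\to(0,m_*,\theta_*)$. Moreover, $M(0,\theta_*)=g/\sqrt\pi$.
\item The vacuum energy density $v(h,m,\theta)=\lim_{N\to\infty}\cE_0/L$ exists. For fixed $g$ and
$\theta$, we have $v(h,m,\theta)-v(h,m,0)\to0$ as $(h,m)\to(0,0)$.
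\end{enumerate}
\end{thm}

Part (3) says that the string tension of a fractional external charge vanishes in the massless
continuum limit. Part (2) covers both lattice versions of the massless model that are in use.

\begin{cor}\label{cor-main}
Let $m=0$ as in \cite{BSK}, or $m=-g^2h/8$ as in \cite{DKPZ}. Then, for all $g>0$ and $\theta\in\R$,
\[
\lim_{h\to0}\ \lim_{N\to\infty}\Delta_N=\frac{g}{\sqrt\pi}.
\]
\end{cor}

Our starting point is the idea of Nakamura and Tadano \cite{NT} for discrete Schr\"odinger operators.
They embed the lattice Hilbert space isometrically as a band-limited subspace of the continuum one,
and obtain norm convergence of the embedded resolvents from the convergence of Fourier symbols and
from relative bounds that are uniform in $h$. We carry this out in Fock space, with a sharp frequency
band around each of the two Fermi points. Since $H_h$ equals $g$ times the operator with parameters
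$(1,gh,m/g)$ in place of $(g,h,m)$, we may take $g=1$.

\begin{thm}\label{thm-circle}
Let $g=1$. There are a Hilbert space $\cH$, lower bounded self-adjoint operators $H(L,m,\theta)$ on
$\cH$ with compact resolvent, isometries $P_h^*:\cH_h\to\cH$ for $N\in4\Z$, and real numbers $c(h,m)$
independent of $N$ and $\theta$, with the following property. Suppose
\begin{equation}\label{eq-limit}
h\to0,\qquad N\in4\Z,\qquad (L,m,\theta)\to(L_*,m_*,\theta_*),\qquad 0<L_*<\infty,
\end{equation}
and write $H=H(L_*,m_*,\theta_*)$ and $H_h'=H_h-Lc(h,m)$. Then, for $z\in\C\setminus\R$ and $\beta>0$,
\[
\norm{P_h^*(H_h'-z)^{-1}P_h-(H-z)^{-1}}\to0,\qquad
\tr e^{-\beta H_h'}\to\tr e^{-\beta H}.
\]
For each $j$, the $j$-th eigenvalue of $H_h'$ tends to that of $H$.
\end{thm}

Here $m_*$ need not be small. We use the traces on one large circle to verify a finite-size
criterion, which then controls all larger circles uniformly in $h$. The proof also shows that the two
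limits commute: $M(m_*,\theta_*)$ is the limit of the gap of $H(L,m_*,\theta_*)$ as $L\to\infty$.
It gives neither a numerical value of $\e_0$ nor a rate in $h$. Some restriction on $m$ is expected
in Theorem~\ref{thm-main}, since computations indicate a critical point at $\theta=\pi$,
$m/g\approx0.33$ \cite{BSBH}.

The value in Corollary~\ref{cor-main} has been confirmed numerically to about four digits
\cite{BSBH,BCCJ}. On the rigorous side, Fr\"ohlich and Seiler \cite{FS} treated the continuum model with a
small mass in its bosonized form. Weingarten and Challifour \cite{WC} studied the continuum limit of
the Euclidean lattice theory in a finite volume, and Mastropietro \cite{Mas} studied a lattice model in
which the vector field is given a mass from the start. Gap theorems for perturbations of classical
systems, such as \cite{Y}, concern the opposite regime $gh\gg1$. For scaling limits of free lattice
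fermions we refer to \cite{OS}. We know of no earlier proof of a volume independent gap for $H_h$
at small $gh$ and $m=0$.

Several ingredients are borrowed. The treatment of the holonomy and the solution of the massless
continuum model on a circle follow Manton \cite{Man}. The mass shift in \eqref{eq-H} is due to
Dempsey, Klebanov, Pufu and Zan \cite{DKPZ}. The operator in Lemma~\ref{lem-transfer} is a version of
Suzuki's quantum transfer matrix \cite{Su}, and ratios like \eqref{eq-st} appear in Gu and Wen \cite{GW}.
To our recollection, a doubling argument for these two ratios is used in a 2026 OpenAI preprint on the
spin-one Haldane gap. That attribution is from memory; we claim no novelty for Lemma~\ref{lem-double},
and we prove it in full.

Both theorems are proved in Section~2, apart from three computations that are left to the Appendix.

\section{Proof}

We set $g=1$. Until the end of Subsection~\ref{sec-circle} we assume $N\in4\Z$, and the constants $c,C>0$
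are uniform in $h$ and in $(L,m,\theta)$ in a compact subset of $(0,\infty)\times\R^2$.

We first solve the Gauss law. It forces $\sum_xn_x=N/2$, and it gives
\[
\bar E:=\frac1N\sum_xE_x=E_0+\frac N4-\frac1N\sum_{x=1}^Nxn_x .
\]
Thus, for given occupation numbers $\nu=(\nu_x)$ with sum $N/2$, the field $E$ is determined by
$\bar E$, which runs over a coset of $\Z$. Let $\cF_h$ be the space of $N/2$ fermions on $N$ sites. The map
\[
|E\rangle\otimes|\nu\rangle\longmapsto(2\pi)^{-1/2}e^{i\alpha\bar E}|\nu\rangle,\qquad\alpha\in[0,2\pi],
\]
is therefore unitary from $\cH_h$ onto $L^2([0,2\pi];\cF_h)$, and we identify these spaces.
In the hopping term $U_x$ becomes $e^{i\alpha/N}$. The operator $\bar E$ becomes $-i\partial_\alpha$ with
the boundary condition
\begin{equation}\label{eq-bc}
u(2\pi)=W_hu(0),\qquad W_h=\exp\Bigl(-\frac{2\pi i}{N}\sum_xxn_x\Bigr).
\end{equation}

We write $\chi_x=N^{-1/2}\sum_{j\in\Z/N\Z}e^{2\pi ijx/N}c_j$. For $k\in\Lambda=\Z\cap[-N/4,N/4)$ we set
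\[
r_k=c_{k+N/4},\quad l_k=c_{k-N/4},\quad\Psi_k=\binom{r_k}{l_k},\quad
p_k=\frac{2\pi k+\alpha}{L},\quad\e_k=\frac{\sin(hp_k)}{h}.
\]
For $-N/2<q\leq N/2$, $q\neq0$, we set
\[
\rho_q=\sum_xe^{-2\pi iqx/N}n_x=\sum_jc_j^*c_{j+q},\qquad\kappa_q=\frac2h\sin\frac{\pi|q|}{N}.
\]
Since $|hp_k|\leq\pi/2$, we have $\e_k\geq0$ for $k\geq0$, $\e_k\leq0$ for $k<0$, and
\begin{equation}\label{eq-symbol}
\tfrac2\pi|p_k|\leq|\e_k|\leq|p_k|,\qquad|\partial_\alpha\e_k|\leq L^{-1},\qquad\kappa_q\geq4|q|/L .
\end{equation}

The field $\phi_x=E_x+\theta/2\pi-(-1)^x/4$ has mean $\bar E+\theta/2\pi$ and satisfies
$\phi_x-\phi_{x-1}=n_x-\frac12$. Hence
\[
\sum_x(E_x+\theta/2\pi)^2=\sum_x\phi_x^2+\frac14\sum_x(-1)^xn_x+\frac N{16}.
\]
Applying Parseval's identity to $\phi$, we obtain, with the Pauli matrices $\sigma_i$ and $\mu=m+h/8$,
\begin{equation}\label{eq-H}
H_h=\frac L2\Bigl(-i\partial_\alpha+\frac\theta{2\pi}\Bigr)^2
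+\sum_{k\in\Lambda}\Psi_k^*(\e_k\sigma_3+\mu\sigma_1)\Psi_k
+\frac1{2L}\sum_{q\neq0}\frac{\rho_q^*\rho_q}{\kappa_q^2}+\frac L{32}.
\end{equation}

\subsection{The embedding and the free Hamiltonian}

Consider the Fock space of fermions $r_k,l_k$, $k\in\Z$, whose vacuum $\Omega$ is annihilated by
\begin{equation}\label{eq-annihilators}
r_k,\ l_k^*\quad(k\geq0),\qquad r_k^*,\ l_k\quad(k<0).
\end{equation}
The adjoints of these operators create \emph{excitations}. A vector is called \emph{finite} if it is a
finite linear combination of occupation basis vectors. Let $\cN_k\in\{0,1,2\}$ count the excitations
with index $k$, and let
\[
\cN=\sum_k\cN_k,\qquad T=1+\sum_k|k+\tfrac12|\,\cN_k .
\]
Each value of $|k+\frac12|$ belongs to four modes, so the exclusion principle gives
\begin{equation}\label{eq-pauli}
\cN^2\leq8T .
\end{equation}
Let $\cF$ be the subspace on which $\sum_k{:}\Psi_k^*\Psi_k{:}=0$. Here and below, colons denote
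subtraction of the vacuum expectation. We set
\[
\cH=L^2([0,2\pi];\cF).
\]
By sending $c_{N/4-1}^*c^*_{N/4-2}\cdots c_{-N/4}^*|0\rangle$ to $\Omega$, we identify $\cF_h$ with the
band-limited subspace of $\cF$ on which $\cN_k=0$ for all $k\notin\Lambda$.

We have $W_hc_jW_h^*=c_{j-1}$ and, since $N/2$ is even, $W_h\Omega=-l_{-1}^*r_{-1}\Omega$.
We define a unitary operator $W$ by
\[
W\Psi_kW^*=\Psi_{k-1},\qquad W\Omega=-l_{-1}^*r_{-1}\Omega .
\]
It permutes the occupation basis of $\cF$ up to signs, and it lowers $Q=\sum_k{:}r_k^*r_k{:}$ by one.
For each finite $f\in\cF$,
\begin{equation}\label{eq-W}
W_hf=Wf\quad\text{and}\quad W_h^*f=W^*f\qquad\text{if $N$ is large}.
\end{equation}

The mass term produces a divergent vacuum energy, which we extract by a rotation. Let
\[
\vartheta(\e)=\frac{\mu\e}{2(1+\e^2)},\qquad R_k=e^{-i\vartheta(\e_k)\sigma_2},\qquad
\cR(\alpha)=\exp\Bigl(-i\sum_{k\in\Lambda}\vartheta(\e_k)\Psi_k^*\sigma_2\Psi_k\Bigr).
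\]
Since $\vartheta$ is odd, the last exponent equals $\sum_j\vartheta(e_j(\alpha))c_{j+N/2}^*c_j$, where
$e_j(\alpha)=-h^{-1}\cos((2\pi j+\alpha)/N)$. From $e_{j-1}(2\pi)=e_j(0)$ we get
$\cR(2\pi)=W_h\cR(0)W_h^*$, so $\cR$ preserves \eqref{eq-bc}. Our isometry is
\[
P_h^*:\cH_h\to\cH,\qquad(P_h^*u)(\alpha)=\cR(\alpha)^*u(\alpha).
\]
We have $R_k^*(\e_k\sigma_3+\mu\sigma_1)R_k=(\e_k+d_3(\e_k))\sigma_3+d_1(\e_k)\sigma_1$, where
\[
d_3(\e)=\e(\cos2\vartheta-1)+\mu\sin2\vartheta,\qquad d_1(\e)=\mu\cos2\vartheta-\e\sin2\vartheta .
\]
The function $d_3$ is odd. With $\jap\e=(1+\e^2)^{1/2}$, Taylor's formula gives
\begin{equation}\label{eq-decay}
|\vartheta|+|d_3|\leq C\jap\e^{-1},\qquad|\vartheta'|+|d_3'|+|d_1|\leq C\jap\e^{-2}.
\end{equation}
Note also that $\jap{\e_k}\geq c\jap k$ by \eqref{eq-symbol}.

Let $\dG(X)$ denote the fermion bilinear with one-particle matrix $X$. Then $\rho_q=\dG(S_q)$ with a
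unitary shift $S_q$. With $R=\bigoplus_kR_k$, we define the $\alpha$-dependent operators
\begin{align*}
A&=-\sum_{k\in\Lambda}\partial_\alpha\bigl(\vartheta(\e_k)\bigr)\Psi_k^*\sigma_2\Psi_k,&
G&=\sum_{k\in\Lambda}d_1(\e_k)\Psi_k^*\sigma_1\Psi_k,\\
K&=\sum_{k\in\Lambda}\bigl(|\e_k|+d_3(|\e_k|)\bigr)\cN_k,&
\tilde\rho_q&=\dG(R^*S_qR).
\end{align*}
We have $\Psi_k^*\sigma_3\Psi_k=\operatorname{sgn}(k+\frac12)(\cN_k-1)$. Hence, by \eqref{eq-H},
the quadratic form of $\cR^*H_h'\cR$ is
\begin{equation}\label{eq-form}
\begin{split}
\fq_h[u]={}&\frac L2\Bigl\|\Bigl(-i\partial_\alpha+\frac\theta{2\pi}+A\Bigr)u\Bigr\|^2
+\jap{u,(K+G+w_h)u}\\
&+\frac1{2L}\sum_{q\neq0}\frac{\norm{\tilde\rho_qu}^2-|q|\norm u^2}{\kappa_q^2},
\end{split}
\end{equation}
where $w_h$ is the scalar function
\[
w_h(\alpha)=-\sum_{k\in\Lambda}\bigl(|\e_k|+d_3(|\e_k|)\bigr)
+\frac1{2L}\sum_{q\neq0}\frac{|q|}{\kappa_q^2}+\frac L{32}-Lc(h,m).
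\]
It will be essential that the divergent part of this function is exactly proportional to $L$.
The following lemma is proved in the Appendix.

\begin{lem}\label{lem-constant}
One can choose $c(h,m)$, independent of $N$ and $\theta$, so that in the limit \eqref{eq-limit} the
function $w_h$ converges uniformly to
\[
w_0(\alpha)=\frac{(\alpha-\pi)^2}{2\pi L}-\frac\pi{6L}+\frac{L\log L}{4\pi^2}
-\sum_{k\in\Z}\Bigl(d_3(|p_k(\alpha)|)-\int_0^{2\pi}d_3(|p_k(\alpha')|)\frac{d\alpha'}{2\pi}\Bigr),
\]
evaluated at $L=L_*$ and $\mu=m_*$.
\end{lem}

We now define the continuum objects, labelled by $h=0$, by the same formulas. In them we take
$\Lambda=\Z$, $\e_k=p_k$, $\mu=m$, $W_0=W$, $\cF_0=\cF$, and
\[
\kappa_q=2\pi|q|/L,\qquad\rho_q=\dG(S_q)=\sum_k\Psi_k^*\Psi_{k+q},\qquad q\in\Z\setminus\{0\}.
\]
Let $\cV$ be the Hilbert space of $u\in\cH$ with
$\norm u_\cV^2=\norm{\partial_\alpha u}^2+\norm{T^{1/2}u}^2<\infty$. For $h\geq0$, the domain of $\fq_h$ is
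the closed subspace
\[
\cV_h=\{u\in\cV\mid u\text{ takes values in }\cF_h,\ u(2\pi)=W_hu(0)\}.
\]
The form $\norm\cdot_\cV^2$ belongs to the operator $-\partial_\alpha^2+T$ with Neumann conditions.
Since $\tr e^{-\beta T}\leq\prod_k(1+e^{-\beta|k+1/2|})^2$, its eigenvalues $\zeta_j$ satisfy
\begin{equation}\label{eq-reference}
\sum_je^{-\beta\zeta_j}<\infty,\qquad\beta>0 .
\end{equation}
In particular, the inclusion $\cV\subset\cH$ is compact.

\subsection{Relative boundedness of the Coulomb energy}

Let $X$ be a Hilbert--Schmidt matrix. The part of ${:}\dG(X){:}$ that commutes with $\cN$ is bounded by
$\norm X\cN$. The parts that create or annihilate a pair are bounded by $\norm X_\HS(\cN+2)$. These standard
estimates and \eqref{eq-pauli} give
\begin{equation}\label{eq-HS}
\norm{{:}\dG(X){:}\,f}\leq C\norm X_\HS\norm{T^{1/2}f}.
\end{equation}

\begin{lem}\label{lem-density}
For $h\geq0$, all $q$ and $\alpha$, and finite $f\in\cF_h$,
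\[
\bigl|\,\norm{\tilde\rho_qf}^2-|q|\norm f^2\bigr|\leq C|q|^{3/4}\norm{T^{1/2}f}^2 .
\]
For fixed $q$, $\alpha$ and finite $f\in\cF$, the vector $\tilde\rho_qf$ converges to its continuum
counterpart in the limit \eqref{eq-limit}.
\end{lem}

\begin{proof}
We decompose $\rho_q=B_q^*+D_q+B_{-q}$ into the parts that change $\cN$ by $2$, $0$ and $-2$.
The operator $D_q$ is the second quantization of a contraction on the space of excitations, so
$\norm{D_qf}\leq\norm{\cN f}$.

The shift $S_q$ moves exactly $|q|$ modes that are filled in $\Omega$ to modes that are empty in $\Omega$.
On the lattice this holds because the filled modes form an arc of length $N/2\geq|q|$ in $\Z/N\Z$. Thus
\[
B_q=\sum_{i=1}^{|q|}\pm a_i'a_i,
\]
where the $a_i,a_i'$ are $2|q|$ distinct operators from \eqref{eq-annihilators}. If $a_i$ has the
index $k_i$, then the Cauchy--Schwarz inequality gives
\[
\norm{B_qf}^2\leq\Bigl(\sum_i\norm{a_if}\Bigr)^2
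\leq\sum_i\frac1{|k_i+\frac12|}\,\norm{T^{1/2}f}^2\leq C\log(2+|q|)\norm{T^{1/2}f}^2 .
\]
The commutator $[B_q,B_q^*]=\sum_i(1-a_i^*a_i-a_i'^*a_i')$ lies between $|q|-\cN$ and $|q|$. Hence
\begin{equation}\label{eq-B}
\bigl|\,\norm{B_q^*f}^2-|q|\norm f^2\bigr|\leq C\log(2+|q|)\norm{T^{1/2}f}^2 .
\end{equation}

Next, $\tilde\rho_q=\rho_q+\dG(X_q)$, where
\begin{equation}\label{eq-X}
X_q=(R^*-1)S_q+S_q(R-1)+(R^*-1)S_q(R-1).
\end{equation}
By \eqref{eq-decay}, $\norm{R-1}_\HS\leq C$, and so $\norm{X_q}_\HS\leq C$. The diagonal of $X_q$ vanishes
unless $h>0$ and $q=N/2$. In that case $S_q=\bigoplus_k\sigma_1$, and the vacuum expectation of
$\dG(X_q)$ is at most $2\sum_{k\in\Lambda}|\vartheta(\e_k)|\leq C\log N$ in absolute value.
By \eqref{eq-HS} and the bounds on $D_q$ and $B_{-q}$, we have in all cases
\[
\norm{(\tilde\rho_q-B_q^*)f}\leq C|q|^{1/4}\norm{T^{1/2}f}.
\]
Together with \eqref{eq-B}, this proves the estimate.

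Now fix $q$ and a finite $f$. For large $N$ the lattice and continuum vectors $\rho_qf$ coincide, because
the terms in which the two sums differ connect two filled modes or two empty modes of $f$.
We extend the lattice matrices $R-1$ and $S_q$ by zero. Then $R-1$ converges in the Hilbert--Schmidt norm
by dominated convergence, while $S_q$ and $S_q^*$ converge strongly. By \eqref{eq-X}, $X_q$ converges in
the Hilbert--Schmidt norm, and \eqref{eq-HS} gives the second assertion.
\end{proof}

In particular, the continuum operator $\tilde\rho_q$ extends to the domain of $T^{1/2}$. The estimate
remains valid there, and $\jap{f',\tilde\rho_qf}=\jap{\tilde\rho_{-q}f',f}$.

\begin{lem}\label{lem-coercive}
Consider the limit \eqref{eq-limit}. For $h=0$ and for small $h>0$,
\[
c\norm u_\cV^2-C\norm u^2\leq\fq_h[u]\leq C\norm u_\cV^2,\qquad u\in\cV_h .
\]
For $J\geq1$, the terms with $|q|>J$ in \eqref{eq-form} contribute at most $CJ^{-1/4}\norm u_\cV^2$ in
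absolute value.
\end{lem}

\begin{proof}
The last assertion follows from Lemma~\ref{lem-density} and $\kappa_q\geq4|q|/L$.
The operators $A$, $G$ and $w_h$ are uniformly bounded by \eqref{eq-decay} and Lemma~\ref{lem-constant}.
By \eqref{eq-symbol} we have $c(T-1)-C\cN\leq K\leq CT$ on $\cF_h$. By \eqref{eq-pauli} this implies
$K\geq cT-C$ with new constants. Hence the first line of \eqref{eq-form} satisfies both asserted bounds,
and the upper bound for $\fq_h$ follows.

For the lower bound, we fix $J$ so large that the terms with $|q|>J$ are absorbed by the first line.
Each of the remaining terms is at least $-C\norm u^2$, because $\norm{\tilde\rho_qu}^2\geq0$.
\end{proof}

Thus $\fq_0$ is closed and bounded from below on $\cV_0$. We define $H(L,m,\theta)$ to be the associated
operator. Its resolvent is compact. In the massless case it is the free boson Hamiltonian, as stated in
the next lemma, whose proof is in the Appendix.

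\begin{lem}\label{lem-massless}
Let $\omega_q=(\pi^{-1}+(2\pi q/L)^2)^{1/2}$. The eigenvalues of $H(L,0,\theta)$, with multiplicity, are
\[
\cE(L)+\sum_{q\in\Z}j_q\omega_q,\qquad j_q\in\{0,1,2,\dots\},\quad\sum_qj_q<\infty .
\]
Here $\cE(L)$ does not depend on $\theta$, and $\cE(L)=c_1L+O(L^{-1})$ as $L\to\infty$, with some $c_1\in\R$.
\end{lem}

\subsection{Proof of Theorem~\ref{thm-circle}}\label{sec-circle}

Let $\cD$ be the set of $\varphi\in\cV_0$ that have only finitely many nonzero components in the
occupation basis. By \eqref{eq-W}, each $\varphi\in\cD$ belongs to $\cV_h$ for small $h$.

\begin{lem}\label{lem-consistent}
The set $\cD$ is dense in $\cV_0$. If $u_h\in\cV_h$ converges weakly in $\cV$ to $u$ in the limit
\eqref{eq-limit}, then $u\in\cV_0$ and
\[
\fq_h(\varphi,u_h)\to\fq_0(\varphi,u),\qquad\varphi\in\cD .
\]
\end{lem}

\begin{proof}
Up to a sign, each basis vector of $\cF$ can be written uniquely as $W^{-j}f$, where $j\in\Z$ and $f$ is
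a basis vector with $Qf=0$. For $u\in\cV$ we put
\begin{equation}\label{eq-unfold}
u_f(\alpha-\pi+2\pi j)=\jap{W^{-j}f,u(\alpha)},\qquad0<\alpha<2\pi,\quad j\in\Z .
\end{equation}
The condition $u(2\pi)=Wu(0)$ says that every $u_f$ extends continuously to $\R$. Therefore $\cV_0$ is
an orthogonal sum, over $f$, of spaces $H^1(\R)\cap L^2(\R,\varrho_f\,dy)$ with locally bounded weights
$\varrho_f\geq1$. Compactly supported functions are dense in each summand, so $\cD$ is dense.

For finite $f$ and small $h$, \eqref{eq-W} gives $\jap{f,u_h(2\pi)}=\jap{W^*f,u_h(0)}$. Both sides are
continuous linear functionals on $\cV$, so $u\in\cV_0$.

By \eqref{eq-decay} and dominated convergence, $A$ and $G$ converge in operator norm. So does $w_h$, by
Lemma~\ref{lem-constant}. The vector $K\varphi$ converges because it involves finitely many $k$. Hence the
first line of \eqref{eq-form} passes to the limit.

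In the second line it suffices, by Lemma~\ref{lem-coercive} and polarization, to consider one $q$.
By Lemma~\ref{lem-density} and dominated convergence, $\tilde\rho_q\varphi$ converges in $\cH$.
The vectors $\tilde\rho_qu_h$ are bounded in $\cH$, and
$\jap{\varphi',\tilde\rho_qu_h}=\jap{\tilde\rho_{-q}\varphi',u_h}$ for $\varphi'\in\cD$. Thus they converge
weakly to the continuum vector $\tilde\rho_qu$, and $\jap{\tilde\rho_q\varphi,\tilde\rho_qu_h}$ has the
required limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-circle}]
We fix $b$ larger than the constant $C$ in Lemma~\ref{lem-coercive}, and put
\[
Y_h=P_h^*(H_h'+b)^{-1}P_h,\qquad Y=(H+b)^{-1}.
\]
Let $f_h$ be a sequence of unit vectors in $\cH$. The vectors $u_h=Y_hf_h\in\cV_h$ satisfy
\[
\fq_h(\varphi,u_h)+b\jap{\varphi,u_h}=\jap{\varphi,f_h},\qquad\varphi\in\cV_h,
\]
so they are bounded in $\cV$. Along a subsequence, $f_h\to f$ weakly in $\cH$, and $u_h\to u$ weakly in
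$\cV$ and hence in the norm of $\cH$. Lemma~\ref{lem-consistent} shows that $u=Yf$. Since $Y$ is compact,
we also have $Yf_h\to Yf$. Thus $(Y_h-Y)f_h\to0$ along the subsequence. The sequence was arbitrary, so
$\norm{Y_h-Y}\to0$.

This gives the convergence of each eigenvalue. Applying the continuous function
$y\mapsto y/(1-(b+z)y)$, which vanishes at $0$, we obtain the convergence of the resolvents at $z\notin\R$.
By Lemma~\ref{lem-coercive} and the min-max principle, the $j$-th eigenvalue of $H_h'$ is at least
$c\zeta_j-C$. The traces now converge by \eqref{eq-reference} and dominated convergence.
\end{proof}

\subsection{A finite-size criterion}

In this subsection $h$, $m$ and $\theta$ are fixed, and $N=2n$ with any integer $n\geq2$. We denote the
eigenvalues of $H_h$ by $\cE_j(n)$, and set
\[
\gamma_n=\Delta_{2n},\qquad Z(n,\beta)=\sum_{j\geq0}e^{-\beta\cE_j(n)} .
\]
The next lemma, proved in the Appendix, gives a second representation of $Z$.

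\begin{lem}\label{lem-transfer}
For each $\beta>0$ there is a summable sequence $\lambda_0(\beta)\geq\lambda_1(\beta)\geq\dots\geq0$ such that
$Z(n,\beta)=\sum_i\lambda_i(\beta)^n$ for all $n\geq2$.
\end{lem}

We introduce
\begin{equation}\label{eq-st}
s(n,\beta)=\log\frac{Z(n,\beta)^2}{Z(2n,\beta)},\qquad
t(n,\beta)=\log\frac{Z(n,\beta)^2}{Z(n,2\beta)} .
\end{equation}
Neither quantity changes when $H_h$ is replaced by $H_h'$. By definition,
\begin{equation}\label{eq-identity}
s(n,2\beta)+2t(n,\beta)=t(2n,\beta)+2s(n,\beta).
\end{equation}
We also put
\[
\xi(n,\beta)=\sum_{i\geq1}\Bigl(\frac{\lambda_i(\beta)}{\lambda_0(\beta)}\Bigr)^n,\qquad
\eta(n,\beta)=\sum_{j\geq1}e^{-\beta(\cE_j(n)-\cE_0(n))}.
\]
Then $s=2\log(1+\xi(n,\beta))-\log(1+\xi(2n,\beta))$, and $t$ has the analogous expression in terms of
$\eta(n,\beta)$ and $\eta(n,2\beta)$. Hence
\begin{equation}\label{eq-compare}
0\leq\log(1+\xi)\leq s\leq2\xi,\qquad0\leq\log(1+\eta)\leq t\leq2\eta .
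\end{equation}
In particular, $\xi\leq2s$ if $s\leq1$, and $\eta\leq2t$ if $t\leq1$. Moreover,
$\xi(n',\beta)\leq\xi(n,\beta)^{n'/n}$ for $n'\geq n$, and $\eta(n,2\beta)\leq\eta(n,\beta)^2$.
It follows that
\begin{equation}\label{eq-square}
\begin{aligned}
s(2n,\beta)&\leq8s(n,\beta)^2&&\text{if }s(n,\beta)\leq1,\\
t(n,2\beta)&\leq8t(n,\beta)^2&&\text{if }t(n,\beta)\leq1 .
\end{aligned}
\end{equation}

\begin{lem}\label{lem-double}
Let $\delta(n,\beta)=\max\{s(n,\beta),t(2n,\beta)\}$. If $\delta=\delta(n,\beta)\leq10^{-4}$, then
\[
s(n,2\beta)\leq3\delta,\qquad\delta(2n,2\beta)\leq500\,\delta^2 .
\]
\end{lem}

\begin{proof}
The first bound follows from \eqref{eq-identity}. By \eqref{eq-square}, $t(2n,2\beta)\leq8\delta^2$.
Then \eqref{eq-identity} at $(n,2\beta)$ gives $s(n,4\beta)\leq8\delta^2+6\delta\leq7\delta$. By
\eqref{eq-square} again, $s(2n,2\beta)\leq72\delta^2$ and $s(2n,4\beta)\leq392\delta^2$. Finally,
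\eqref{eq-identity} at $(2n,2\beta)$ gives
\[
t(4n,2\beta)\leq s(2n,4\beta)+2t(2n,2\beta)\leq408\,\delta^2 .\qedhere
\]
\end{proof}

To identify the limiting mass, we have to compare the gaps at different sizes from both sides.

\begin{lem}\label{lem-criterion}
Suppose $\delta(n_0,\beta_0)\leq10^{-4}$ for some $n_0\geq2$ and $\beta_0\geq1$. Then
$\bar\gamma_n=\min\{\gamma_n,1\}$ and $\cE_0(n)/n$ have limits $\bar\gamma_\infty$ and $e_\infty$.
There are $x_0$ and $C$, depending only on $\beta_0$, such that
\[
|\bar\gamma_n-\bar\gamma_\infty|\leq C\frac{\log x}x,\qquad
\Bigl|\frac{\cE_0(n)}n-e_\infty\Bigr|\leq\frac C{n_0x^2}\qquad\text{if }x=\frac n{n_0}\geq x_0 .
\]
\end{lem}

\begin{proof}
Let $n_k=2^kn_0$, $\beta_k=2^k\beta_0$ and $\delta_k=\delta(n_k,\beta_k)$. Lemma~\ref{lem-double} gives
\[
500\,\delta_k\leq20^{-2^k}\leq e^{-2^{k+1}},
\]
and shows that $\xi(n_k,\beta_k)$ and $\xi(n_k,2\beta_k)$ are at most $6\delta_k$. Therefore
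\begin{equation}\label{eq-xi}
\xi(n,\beta_k),\ \xi(n,2\beta_k)\leq(6\delta_k)^{n/n_k}\leq\tfrac1{80}e^{-2n/n_0},\qquad n\geq n_k .
\end{equation}
We put $\tau_k=2\log\lambda_0(\beta_k)-\log\lambda_0(2\beta_k)$. Inserting
$Z=\lambda_0^n(1+\xi)$ in the definition of $t$, we obtain
\begin{equation}\label{eq-extensive}
|t(n,\beta_k)-n\tau_k|\leq\tfrac1{40}e^{-2n/n_0},\qquad n\geq n_k .
\end{equation}
At $n=2n_k$ this gives $2n_k\tau_k\leq\delta_k+\frac1{40}e^{-2^{k+2}}\leq\frac1{20}e^{-2^{k+1}}$. Using
\eqref{eq-extensive} once more, we find
\begin{equation}\label{eq-t}
t(n,\beta_k)\leq\frac n{20n_k}\,e^{-2^{k+1}},\qquad n\geq n_k .
\end{equation}

Let $x=n/n_0$ be large, and choose $j$ and $k$ such that
\[
\log x\leq2^j<2\log x,\qquad\beta_k\leq x<2\beta_k .
\]
For $x\geq x_0(\beta_0)$ we have $0\leq j\leq k$ and $n_k\leq n$. Let $n',n''\in[n,2n]$ be integers.
By \eqref{eq-t}, $t(n'',\beta_j)\leq1/2$, and so $\eta(n'',\beta_j)\leq1$. Hence
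\[
t(n'',\beta_k)\leq2\eta(n'',\beta_k)\leq2e^{-(\beta_k-\beta_j)\bar\gamma_{n''}} .
\]
On the other hand, \eqref{eq-compare}, \eqref{eq-extensive} and $n'\leq2n''$ give
\[
\tfrac12e^{-\beta_k\gamma_{n'}}\leq t(n',\beta_k)\leq2t(n'',\beta_k)+e^{-2x}
\leq5e^{-(\beta_k-\beta_j)\bar\gamma_{n''}},
\]
where the last step uses $\beta_k\bar\gamma_{n''}\leq x$. Taking logarithms, we get
\[
\gamma_{n'}\geq\bar\gamma_{n''}-\frac{\beta_j+\log10}{\beta_k}\geq\bar\gamma_{n''}-C\frac{\log x}x .
\]
The right-hand side is at most $1$, so the same bound holds for $\bar\gamma_{n'}$. As $n'$ and $n''$ are
arbitrary, the oscillation of $\bar\gamma$ on $[n,2n]$ is at most $Cx^{-1}\log x$. Summing over the intervals
$[2^in,2^{i+1}n]$, $i\geq0$, proves the assertions on $\bar\gamma_n$.

Finally, let $k\geq0$ be arbitrary and $n_k\leq n\leq n_{k+1}$. By \eqref{eq-xi} and \eqref{eq-t},
$\xi(n,\beta_k)$ and $\eta(n,\beta_k)$ are at most $1$. Comparing the two representations of $Z$, we get
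$|\beta_k\cE_0(n)+n\log\lambda_0(\beta_k)|\leq\log2$. Thus the oscillation of $\cE_0(n)/n$ on
$[n_k,n_{k+1}]$ is at most $2\cdot4^{-k}/n_0$, and summation over $k$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}

Let $Z_c(L,\beta)=\tr e^{-\beta H(L,0,\theta)}$. By Lemma~\ref{lem-massless} it is independent of $\theta$.
Since $2\omega_q\geq\pi^{-1/2}+2\pi|q|/L$, we have for $L,\beta\geq1$
\begin{align*}
\log Z_c(L,\beta)&=-\beta\cE(L)-\sum_{q\in\Z}\log(1-e^{-\beta\omega_q})\\
&=-c_1\beta L+O(\beta/L)+O\bigl(Le^{-\beta/(2\sqrt\pi)}\bigr).
\end{align*}
Hence we can fix a large $L_0$ such that, with $\beta_0=L_0^{1/2}$,
\[
\log\frac{Z_c(L_0,\beta_0)^2}{Z_c(2L_0,\beta_0)}<10^{-4},\qquad
\log\frac{Z_c(2L_0,\beta_0)^2}{Z_c(2L_0,2\beta_0)}<10^{-4}.
\]
Let $n_0=n_0(h)$ be the least even integer with $2n_0h\geq L_0$. By Theorem~\ref{thm-circle},
$s(n_0,\beta_0)$ and $t(2n_0,\beta_0)$ tend to these two logarithms whenever
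$(h,m,\theta)\to(0,0,\theta_*)$. By periodicity we may restrict $\theta$ to the compact set $[0,2\pi]$.
So there is $\e_0\in(0,1]$ such that
\[
\delta(n_0,\beta_0)\leq10^{-4}\qquad\text{for }h\leq\e_0,\ |m|\leq\e_0,\ \theta\in\R .
\]

We apply Lemma~\ref{lem-criterion}. Here $x=L/(2n_0h)$ and $L_0\leq2n_0h\leq L_0+4$. Thus the limit $v$
exists, and there are absolute constants $L_1$ and $C$ such that
\begin{equation}\label{eq-uniform}
\bigl|\min\{\Delta_N,1\}-\bar\gamma_\infty\bigr|\leq C\frac{\log L}L\leq\frac1{100},\qquad
\Bigl|\frac{\cE_0}L-v\Bigr|\leq\frac C{L^2}\qquad\text{for }L\geq L_1 .
\end{equation}
Let $N_1$ be the least multiple of $4$ with $N_1h\geq L_1$. By Lemma~\ref{lem-massless}, the gap of
$H(L,0,\theta)$ is $\omega_0=\pi^{-1/2}=0.564\ldots$ for every $L$. Using Theorem~\ref{thm-circle} as before,
we can decrease $\e_0$ so that $|\Delta_{N_1}-\pi^{-1/2}|\leq1/100$ in the whole range of parameters.
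Then \eqref{eq-uniform} gives
\[
\bigl|\min\{\Delta_N,1\}-\pi^{-1/2}\bigr|\leq3/100\qquad\text{for all even $N$ with }L\geq L_1 .
\]
In particular $1/2\leq\Delta_N<1$, and the minimum in \eqref{eq-uniform} equals $\Delta_N$. This proves (1).

Next let $(h,m,\theta)\to(0,m_*,\theta_*)$ within the same range. We fix $L_*>L_1$, choose $N\in4\Z$ with
$Nh\to L_*$, and denote the gap of $H(L_*,m_*,\theta_*)$ by $\Delta^c(L_*)$. By (1) and
Theorem~\ref{thm-circle},
\[
\limsup\bigl|\Delta_\infty(h,m,\theta)-\Delta^c(L_*)\bigr|\leq C\frac{\log L_*}{L_*}.
\]
Since $L_*$ is arbitrary, $\Delta^c(L_*)$ has a limit $M(m_*,\theta_*)$ as $L_*\to\infty$, and
$\Delta_\infty(h,m,\theta)$ tends to the same number. If $m_*=0$, then $\Delta^c(L_*)=\pi^{-1/2}$ for all
$L_*$. This proves (2).

Finally, neither $c(h,m)$ nor $\cE(L_*)$ depends on $\theta$. Thus Theorem~\ref{thm-circle} and
\eqref{eq-uniform} give
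\[
\limsup_{(h,m)\to(0,0)}|v(h,m,\theta)-v(h,m,0)|\leq2CL_*^{-2}.
\]
Letting $L_*\to\infty$ proves (3). The case of general $g$ follows by scaling.\qed

\appendix
\section{Appendix}

This appendix contains the three computations postponed in Section~2.

\begin{proof}[Proof of Lemma~\ref{lem-constant}]
We treat the three sums in $w_h$ separately. The first is a geometric sum:
\[
\sum_{k\in\Lambda}|\e_k|=\frac1h\sum_{j=-N/4}^{N/4-1}\cos\frac{2\pi j+\alpha}N
=\frac{\cos((\alpha-\pi)/N)}{h\sin(\pi/N)}
=\frac L{\pi h^2}-\frac{(\alpha-\pi)^2}{2\pi L}+\frac\pi{6L}+O(N^{-2}).
\]

The mean over $\alpha$ of $\sum_{k\in\Lambda}d_3(|\e_k|)$ equals $LI(h,m)$, where
\[
I(h,m)=\frac1{2\pi}\int_{-\pi/2h}^{\pi/2h}d_3\bigl(|\sin(hp)|/h\bigr)\,dp .
\]
By \eqref{eq-symbol} and \eqref{eq-decay}, $d_3(|\e_k|)$ differs from its mean by at most $C\jap k^{-2}$.
For fixed $k$ it converges uniformly in $\alpha$. Hence $\sum_kd_3(|\e_k|)-LI(h,m)$ converges uniformly to
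the series in $w_0$.

For the third sum, the function $F(y)=y/(4\sin^2\pi y)-1/(4\pi^2y)$ extends continuously to $[0,1/2]$, and
\[
\frac1{2L}\sum_{q\neq0}\frac{|q|}{\kappa_q^2}
=\frac L2\sum_{q\neq0}\Bigl(\frac1{4\pi^2|q|}+\frac1NF\Bigl(\frac{|q|}N\Bigr)\Bigr)
=\frac L{4\pi^2}\log\frac Lh+c_2L+o(1)
\]
with an absolute constant $c_2$. The assertion therefore holds with
\[
c(h,m)=-\frac1{\pi h^2}-I(h,m)-\frac{\log h}{4\pi^2}+c_2+\frac1{32}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-massless}]
We use the boson--fermion correspondence \cite[Lecture~5]{KR}, \cite{Ha} in the following form. The operators
\[
b_q=q^{-1/2}\sum_kr_k^*r_{k+q},\qquad b_{-q}=q^{-1/2}\sum_kl_{k+q}^*l_k,\qquad q\geq1,
\]
satisfy the canonical commutation relations and commute with $Q$ and $W$. The subspace $\{Q=j\}$ of $\cF$
is their Fock space, with vacuum $W^{-j}\Omega$, and
\[
T-1=Q^2+\sum_{q\neq0}|q|\,b_q^*b_q .
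\]

For $m=0$ and $h=0$ we have $A=G=0$, $d_3=0$ and $\tilde\rho_q=\rho_q=|q|^{1/2}(b_q+b_{-q}^*)$. Moreover,
\[
K=\frac{2\pi}L(T-1)+\frac{2(\alpha-\pi)}LQ .
\]
With the variable $y=\alpha-\pi+2\pi Q$ of \eqref{eq-unfold}, the space $\cH$ becomes the tensor product of
$L^2(\R)$ and the boson Fock space. Then $\fq_0$ is the form of
\begin{align*}
&\frac L2\Bigl(-i\partial_y+\frac\theta{2\pi}\Bigr)^2+\frac{y^2}{2\pi L}-\frac\pi{6L}+\frac{L\log L}{4\pi^2}\\
&\qquad+\sum_{q\neq0}\Bigl(\kappa_qb_q^*b_q+\frac{(b_q^*+b_{-q})(b_q+b_{-q}^*)-1}{4\pi\kappa_q}\Bigr).
\end{align*}
Conjugation by $e^{i\theta y/2\pi}$ removes $\theta$. The first two terms are then a harmonic oscillator of
frequency $\omega_0=\pi^{-1/2}$. For $q\geq1$, the terms with indices $\pm q$ form two oscillators of
frequency $\omega_q=(\kappa_q^2+\pi^{-1})^{1/2}$, with total ground state energy
$\omega_q-\kappa_q-(2\pi\kappa_q)^{-1}=O(q^{-3})$.

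This diagonalizes the form in which the Coulomb terms with $|q|>J$ are omitted. By Lemma~\ref{lem-coercive}
and the min-max principle, its eigenvalues converge to those of $\fq_0$ as $J\to\infty$. We obtain the stated
spectrum, with
\[
\cE(L)=\frac{\omega_0}2+\sum_{q\geq1}\Bigl(\omega_q-\kappa_q-\frac L{4\pi^2q}\Bigr)
+\frac{L\log L}{4\pi^2}-\frac\pi{6L}.
\]

Let $f(p)=(p^2+\pi^{-1})^{1/2}-p$. Then $f''$ is integrable on $(0,\infty)$, $f(p)\to0$ as $p\to\infty$, and
$\int_0^Xf=(2\pi)^{-1}\log X+\mathrm{const}+o(1)$ as $X\to\infty$. The trapezoidal rule gives, uniformly in $J$,
\[
\frac{f(0)}2+\sum_{q=1}^Jf(\kappa_q)=\frac L{2\pi}\int_0^{2\pi J/L}f(p)\,dp+\frac{f(\kappa_J)}2+O(L^{-1}).
\]
We insert this in $\cE(L)$ and let $J\to\infty$. The terms containing $\log J$ and $\log L$ cancel, and
$\cE(L)=c_1L+O(L^{-1})$ remains.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-transfer}]
By \eqref{eq-gauss}, $\cH_h$ has an orthonormal basis labelled by the integer sequences $(E_x)$ such that
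\begin{equation}\label{eq-admissible}
E_x-E_{x\pm1}\in\{0,1\}\qquad\text{for all even }x .
\end{equation}
We order the fermions as $x=1,\dots,N$. The nonzero matrix elements of $\chi_x^*U_x\chi_{x+1}$ are then $1$
for $x<N$ and $(-1)^{n-1}$ for $x=N$. We remove this sign by multiplying each basis vector by
$(-1)^{(n-1)E_N}$. Now $H_h=V-(2h)^{-1}\mathsf A$, where $\mathsf A$ is the adjacency operator that changes
one $E_x$ by $\pm1$ subject to \eqref{eq-admissible}, and
\[
V=\sum_{x\text{ even}}V_+(E_x)+\sum_{x\text{ odd}}V_-(E_x),\qquad
V_\pm(e)=\frac h2\Bigl(e+\frac\theta{2\pi}\Bigr)^2\pm2me-\frac m2 .
\]

Consider the right-continuous paths $\omega:[0,\beta]\to\Z$ with $\omega(0)=\omega(\beta)$ and finitely many
jumps, each of size $\pm1$. We give them the counting measure in the initial value and in the number and signs
of the jumps, and the Lebesgue measure in the ordered jump times. Let $\nu_\pm$ be this measure multiplied by
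\[
(2h)^{-\#\text{jumps}}\exp\Bigl(-\int_0^\beta V_\pm(\omega(\tau))\,d\tau\Bigr).
\]
By the Dyson expansion, the total mass of $\nu_\pm$ is the trace of $e^{-\beta(V_\pm-(U+U^*)/2h)}$ on
$\ell^2(\Z)$, which is finite.

Let $\mathsf k(\omega,\omega')=1$ if $\omega(\tau)-\omega'(\tau)\in\{0,1\}$ for all $\tau$, and
$\mathsf k(\omega,\omega')=0$ otherwise. This bounded kernel defines a Hilbert--Schmidt operator
$\mathsf K:L^2(\nu_-)\to L^2(\nu_+)$, which does not depend on $n$. We expand $\tr e^{-\beta H_h}$ in powers
of the bounded operator $\mathsf A$, and sort the jumps according to their links. All terms are nonnegative,
and simultaneous jumps on different links form a null set. Hence
\[
Z(n,\beta)=\int\prod_{x\text{ even}}\mathsf k(\omega_x,\omega_{x-1})\,\mathsf k(\omega_x,\omega_{x+1})\,
d\nu_+(\omega_x)\,d\nu_-(\omega_{x+1})=\tr\bigl((\mathsf K\mathsf K^*)^n\bigr).
\]
We take for $\lambda_i(\beta)$ the eigenvalues of the nonnegative trace class operator $\mathsf K\mathsf K^*$.
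\end{proof}

\end{document}
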